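\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjec}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\T}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\ep}{\epsilon}
\newcommand{\KK}{\mathsf K}
\newcommand{\PP}{\mathsf P}

\title[Self-trapped shells]{Self-Trapped Shells and the Failure of Soliton Resolution for the Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider radial solutions of $i\partial_tu+\Delta u+|u|^{p-1}u=0$ in $\R^d$, $d\ge2$, for short range, mass subcritical powers $1+\frac2d<p<1+\frac4d$. For all such $d$ and $p$ we prove that solitons and free waves do not exhaust the asymptotic states: there are solutions of any mass that concentrate on a thin expanding sphere. In the plane, for an interval of powers, soliton resolution fails on an open set of radial data. The weaker decomposition into a free wave and a sublinearly spreading part holds for all radial solutions if $p>1+\frac4{2d-1}$, and fails below this exponent. We also construct a self-similar weakly localized state for a smooth, compactly supported, time independent interaction in $\R^3$.
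\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study radial solutions of the focusing equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,
\end{equation}
under the standing assumption
\begin{equation}\label{range}
d\ge2,\qquad 1+\tfrac2d<p<1+\tfrac4d .
\end{equation}
Typical examples are $|u|u$ in $\R^3$ and the powers $2<p<3$ in $\R^2$. In this range every $H^1$ solution is global and bounded in $H^1$, and ground states are orbitally stable \cite{Caz}. The interaction is of short range: with the opposite sign, all solutions with data in $\Sigma=\{f\in H^1:xf\in L^2\}$ are asymptotically free in $L^2$ \cite{TY}.

The soliton resolution conjecture, or asymptotic completeness \cite{Sof,LS}, predicts that solutions split, at least generically, into coherent structures and a free wave. We shall disprove a weak form of this property.

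\begin{defin}\label{def}
Let $\mathbf G$ be the group of unitary operators on $L^2$ generated by translations, dilations and multiplications by $e^{i(\theta+k\cdot x)}$. A solution $u$ \emph{resolves} if for every $\eta>0$ there are $u_+,\phi_1,\dots,\phi_J\in L^2$, times $t_n\to\infty$ and $g_{j,n}\in\mathbf G$ such that
\[
\Big\|u(t_n)-e^{it_n\Delta}u_+-\sum_{j\le J}g_{j,n}\phi_j\Big\|_{L^2}\le\eta\quad\text{for all }n.
\]
\end{defin}

The definition allows breathers, drifting parameters and infinite trains of solitons as in \cite{LLT}, and it asks for only one sequence of times.

Let $Q$ be the \emph{one dimensional} ground state, that is, the positive even solution of $Q''-Q+Q^p=0$ in $H^1(\R)$. Put
\[
\nu=\frac{(d-1)(p-1)}{5-p}\in(0,1),\qquad c_*=2\sqrt{\frac{5-p}{p+3}},\qquad p_*=1+\frac4{2d-1}.
\]
The exponent $p_*$ lies in the range \eqref{range}, and $p<p_*$ is equivalent to $\nu<\frac12$. The first two theorems are the main results.

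\begin{thm}[Expanding shells]\label{thm:shell}
Let $V=0$, or let $V>0$ and $p<p_*$. There are a radial solution $u\in C(\R;\Sigma)$ of \eqref{NLS} and real functions $R(t),\theta(t)$ such that, with $\lambda=R^\nu$,
\begin{equation}\label{shell}
\lim_{t\to\infty}\Big\|u(t)-\lambda^{-\frac2{p-1}}Q\Big(\frac{|x|-R}{\lambda}\Big)e^{i\theta+\frac i2\dot R(|x|-R)}\Big\|_{H^1}=0,
\end{equation}
where
\begin{equation}\label{Rlaw}
R(t)=(1+o(1))\begin{cases}\big((1+\nu)c_*t\big)^{\frac1{1+\nu}},&V=0,\\ Vt,&V>0.\end{cases}
\end{equation}
This solution does not resolve. In particular, soliton resolution fails for every $d$ and $p$ in \eqref{range}.
\end{thm}

The next theorem shows that restricting to generic radial data does not save the conjecture. Let $\Sigma^2=\{f\in H^2:|x|^2f\in L^2\}$.

\begin{thm}[Failure on an open set]\label{thm:open}
Let $d=2$ and $\frac{23}{10}\le p<\frac73$. There is a nonempty open subset of $\Sigma^2_{rad}(\R^2)$ on which no solution resolves. For each of these solutions there are $c>0$ and $R(t)\sim t$ such that, for all large $t$,
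\begin{equation}\label{open}
\int_{||x|-R(t)|\le t^\nu}|u(t)|^2\,dx\ge c,\qquad \|u(t)\|_{L^\infty}\sim t^{-\frac2{5-p}}.
\end{equation}
\end{thm}

By scaling, both theorems provide examples of any mass, and examples that are arbitrarily small in $H^1$. The exponent $p_*$ is the exact threshold for shells of positive speed.

\begin{thm}[The free channel]\label{thm:free}
If $p>p_*$, then for every radial $H^1$ solution there is $u_+\in H^1$ such that
\begin{equation}\label{cone}
\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2(|x|\ge\delta t)}=0\qquad\text{for all }\delta>0.
\end{equation}
If $p<p_*$, this fails for the solutions of Theorem \ref{thm:shell} with $V>0$.
\end{thm}

Finally, the part that is not free can spread even if the interaction is smooth, autonomous and compactly supported.

\begin{thm}[A self-similar halo]\label{thm:halo}
There are a real function $\mathcal N\in C_c^\infty(\R^3\times\R)$, radial in $x$, and a smooth radial solution of $i\partial_tu+\Delta u=\mathcal N(x,|u|^2)u$ on $[t_0,\infty)\times\R^3$, bounded in $H^1$, such that
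\[
\lim_{t\to\infty}\big\|u(t)-e^{3it^{1/3}}t^{-\frac12}S(t^{-\frac13}x)\big\|_{L^2}=0,\qquad S(x)=e^{-|x|}/|x|.
\]
\end{thm}

We now describe the background. Soliton resolution is a theorem for the radial energy critical wave equation \cite{DKM,JL}. For Schr\"odinger equations with a non-integrable power nonlinearity, the general results concern the separation of the free wave from the rest. Tao obtained such a separation for the radial cubic equation in $\R^3$ \cite{Tao04}. For intercritical powers and $d\ge5$ he proved that the rest approaches finitely many translated compact pieces \cite{Tao07}. Recent work of Jia \cite{Jia} and of Hassell, Jia and Wu \cite{HJW} treats scattering away from finitely many rays, for mass supercritical interactions.

Our starting point is the paper of Liu and Soffer \cite{LS}. For a large class of localized interactions in $\R^3$, they decompose a bounded radial solution into a free wave and a \emph{weakly localized} part, which may spread sublinearly. They point out that this part could contain a self-similar halo, with positive mass and no energy. Soffer and Wu \cite{SW} built such states with time dependent potentials, and left open whether a purely nonlinear equation has them. Theorem \ref{thm:shell} with $V=0$ gives spreading weakly localized states of zero energy for the pure power equation. Theorem \ref{thm:halo} realizes the self-similar scenario of \cite{LS} for an autonomous equation. For pure powers in $\R^3$, the decay hypothesis of \cite{LS} follows from the radial Sobolev inequality when $p>2$. Theorem \ref{thm:free} shows that the true threshold for \eqref{cone} is $p=\frac95$.

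A counterexample of another kind was found by Chen, Holmer and Shen \cite{CHS} for the non-radial critical wave equation. Their solution has a soliton core whose shape does not converge. The solutions of Theorems \ref{thm:shell} and \ref{thm:open} have no core at all.

The mechanism is the following. A fixed mass spread over a sphere of radius $R$ has mass $R^{1-d}$ per unit area, and the one dimensional soliton of that mass has width $\lambda=R^\nu$. The shell is thin exactly when $\nu<1$, which is the mass subcritical condition. It has time to adjust to the growth of $R$ if $\lambda^2\ll t$.

Ring-shaped waves have a long history in physics; see for example \cite{LOC}. In the mass supercritical range, rings that collapse in finite time were found formally by Fibich, Gavish and Wang \cite{FGW}, and constructed by Merle, Rapha\"el and Szeftel \cite{MRS} and by Holmer, Perelman and Roudenko \cite{HPR}. The shell with $V=0$ is the subcritical counterpart of these solutions. We prove Theorem \ref{thm:shell} by the scheme of \cite{MRS}, which goes back to \cite{Mer,Mar}: an expansion to high order, followed by an energy estimate backward in time.

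That scheme gives no open set of data, and the stability of collapsing rings is listed as an open problem in \cite{MRS}. The proof of Theorem \ref{thm:open} does not linearize around $Q$. We show that a rescaled pseudo-conformal energy is almost monotone. The main new tool is a virial inequality whose weight is chosen at each time by solving an obstacle problem (Proposition \ref{prop:virial}). The weight follows all clusters of mass without any information on their number or motion. One must also prevent a small soliton from forming at the origin. As for the standing rings of \cite{Rap,RS}, this is done by proving extra regularity away from the ring.

\begin{rem}
Let $d=3$ and $2<p<\frac73$. The shell with $V=0$ satisfies hypotheses (H1) and (H2) of \cite{LS}, has no free part, and has $\int|x||u|^2\sim t^{\frac{5-p}{p+3}}\gg t^{\frac12}$. So the bound $t^{\frac12}$ in \cite[Theorem 1.1]{LS} needs more decay than (H2) alone. Stronger decay is indeed assumed where that bound is derived, in \cite[Section 4]{LS}.
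\end{rem}

\begin{rem}
Three limitations should be stated. The set in Theorem \ref{thm:open} is open among radial data, and shells are presumably unstable to non-radial perturbations. Shells have vanishing amplitude, so they are consistent with versions of the conjecture in which the radiation need only be uniformly small, as in \cite{Cha}. Nothing is claimed for pure powers $p\ge1+\frac4d$.
\end{rem}

\section{Notations and Preliminaries}

\subsection{Notations}
We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. We set $r=|x|$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $\la f,g\ra=\operatorname{Re}\int f\bar g$. The cutoff $\chi\in C_c^\infty(-2,2)$ takes values in $[0,1]$ and equals $1$ on $[-1,1]$. Further,
\[
F(z)=|z|^{p-1}z,\qquad G(z)=\frac{|z|^{p+1}}{p+1},\qquad a=\frac{(d-1)(p-1)}2,\qquad c_d=\frac{(d-1)(d-3)}4 .
\]
The differential $F'(z)$ is a symmetric real linear map of $\mathbb C$.

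We use the standard theory of \eqref{NLS} from \cite{Caz,Tsu}. The flow is global and continuous in $L^2$, and it preserves $H^1$ and $\Sigma$. Mass and energy are conserved, and the virial identities hold in $\Sigma$.

\subsection{The one dimensional ground state}
We have $Q\sim e^{-|y|}$ and $\int Q^{p+1}=\frac{2(p+1)}{p+3}\int Q^2$. The operators
\[
L_+=-\partial_y^2+1-pQ^{p-1},\qquad L_-=-\partial_y^2+1-Q^{p-1}
\]
have kernels spanned by $Q'$ and $Q$ respectively. The function $\Lambda Q=\frac1{p-1}Q+\frac12yQ'$ satisfies $L_+\Lambda Q=-Q$ and, since $p<5$, $\la\Lambda Q,Q\ra>0$. Weinstein's coercivity estimate \cite{Wei} states that for some $c\in(0,1)$ and all $f\in H^1(\R;\mathbb C)$,
\begin{equation}\label{wein}
\la F'(Q)f,f\ra\le(1-c)\|f\|_{H^1}^2+c^{-1}\big(\la f,Q\ra^2+\la f,iQ\ra^2+\la f,Q'\ra^2\big).
\end{equation}

Let $\mathcal Y$ be the space of smooth functions each of whose derivatives is bounded by $Q$ times a polynomial. Let $f\in\mathcal Y$ be real and orthogonal to the kernel of $L_\pm$. By the Fredholm alternative and variation of constants, $L_\pm g=f$ has a solution $g\in\mathcal Y$. It can be taken even if $f$ is even.

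\subsection{Mass on a thin shell}

\begin{lem}\label{lem:thin}
Let $\Omega_t=\{||x|-R(t)|\le W(t)\}$, where $R\lesssim t$ and $W/R\to0$. Then $\|e^{it\Delta}u_+\|_{L^2(\Omega_t)}\to0$ for all $u_+\in L^2$. A radial solution with $\liminf_{t\to\infty}\|u(t)\|_{L^2(\Omega_t)}>0$ does not resolve.
\end{lem}

\begin{proof}
Since $|\Omega_t|=o(t^d)$, the first claim follows from the dispersive estimate and density. Let $\psi_t=1_{\Omega_t}u(t)$. We claim that $\sup_{g\in\mathbf G}|\la\psi_t,g\phi\ra|\to0$ for each $\phi\in L^2$. We may take $\phi$ bounded with compact support. Then $g\phi$ is supported in a ball $B$ of some radius $\rho$, and $|g\phi|\lesssim\rho^{-d/2}$.

If $\rho\le\sqrt{WR}$, radial symmetry gives $\|\psi_t\|_{L^2(B)}^2\lesssim(\rho/R)^{d-1}\to0$. Otherwise we use $|B\cap\Omega_t|\lesssim W\rho^{d-1}$, which gives $\|g\phi\|_{L^2(\Omega_t)}^2\lesssim W/\rho\to0$. This proves the claim. Pairing the difference in Definition \ref{def} with $\psi_{t_n}$ now gives $\eta\ge\liminf\|\psi_t\|$, which is impossible for small $\eta$.
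\end{proof}

\section{Approximate Shells}\label{sec:app}

In this section and the next, $V$ is fixed as in Theorem \ref{thm:shell}.

\subsection{The equation for the profile}
Given $R(t)$ and $\theta(t)$, set
\[
\lambda=R^\nu,\quad \xi=\frac{\dot R}2,\quad y=\frac{r-R}\lambda,\quad h=\frac\lambda R,\quad b=\frac{\lambda^2\dot R}R,\quad \kappa=\lambda^3\dot\xi,\quad\omega=\lambda^2(\dot\theta-\xi^2).
\]
Let $\partial_s=\lambda^2\partial_t$, taken at fixed $y$. Then
\begin{equation}\label{bh}
h_s=(\nu-1)bh,\qquad b_s=(2\nu-1)b^2+2h\kappa .
\end{equation}
A profile $f(y)$ defines the radial function
\[
\T f=r^{-\frac{d-1}2}\lambda^{-\frac12}f(y)\,e^{i\theta+i\xi(r-R)} .
\]
Up to the factor $|\mathbb S^{d-1}|^{1/2}$, $\T$ is an isometry from $L^2(-1/h,\infty)$ onto $L^2_{rad}$. The exponent $\nu$ is chosen so that $R^{-\frac{d-1}2}\lambda^{-\frac12}=\lambda^{-\frac2{p-1}}$. Direct computation gives
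$(i\partial_t+\Delta)\T P+F(\T P)=\lambda^{-2}\T\mathcal E(P)$, where
\begin{equation}\label{profile}
\mathcal E(P)=iP_s+P_{yy}-i\nu b\big(\tfrac12+y\partial_y\big)P-(\omega+\kappa y)P-\frac{c_dh^2P}{(1+hy)^2}+\frac{F(P)}{(1+hy)^a}.
\end{equation}

\subsection{Expansion to all orders}
We look for $P,\omega,\kappa$ as polynomials in $(b,h)$, with $\partial_s$ acting through \eqref{bh}. A subscript $n$ denotes a homogeneous part of degree $n$.

\begin{lem}\label{lem:formal}
For every $n_0$ there are polynomials $P=Q+\sum_{n=1}^{n_0}P_n$ with coefficients in $\mathcal Y$, and $\omega=1+\sum_{n=1}^{n_0}\omega_n$, $\kappa=\sum_{n=1}^{n_0}\kappa_n$ with real coefficients, such that the Taylor series of $\mathcal E(P)$ in $(b,h)$ has no terms of degree $\le n_0$. Moreover $\kappa=h\tilde\kappa$ for a polynomial $\tilde\kappa$ with $\tilde\kappa(0,0)=-\frac{4a}{p+3}$.
\end{lem}

\begin{proof}
We argue by induction. At step $n$ we also require that $\int|P|^2-\int Q^2$ has no terms of degree $\le n$, and that $P$ is even in $y$ when $h=0$.

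Since $\kappa$ has no constant term, $\partial_s$ raises the degree. So the part of degree $n$ of $\mathcal E(P)$ is
\[
-L_+\operatorname{Re}P_n-iL_-\operatorname{Im}P_n-(\omega_n+\kappa_ny)Q+f_n,
\]
where $f_n$ is determined by the earlier steps. Writing $F(P)=Q^pF(P/Q)$ and expanding $F$ at $1$, we see that $f_n$ has coefficients in $\mathcal Y$.

As formal series, $\operatorname{Im}\int\mathcal E(P)\bar P=\frac12\partial_s\int|P|^2$. Apply this to the polynomials from step $n-1$. In degree $n$ the left side is $\la\operatorname{Im}f_n,Q\ra$ and the right side is zero. Hence we can solve for $\operatorname{Im}P_n$.

As $\la yQ,Q'\ra\ne0$, one choice of $\kappa_n$ makes $\operatorname{Re}f_n-\kappa_nyQ$ orthogonal to $Q'$. We can then solve for $\operatorname{Re}P_n$. The free parameter $\omega_n$ adds $\omega_n\Lambda Q$ to $P_n$, and we use it to meet the condition on $\int|P|^2$.

At $h=0$ the function $f_n$ is even. So $\kappa_n$ vanishes there and $P_n$ can be taken even. Finally $\operatorname{Re}f_1=-ahyQ^p$, which gives $\frac12\kappa_1\int Q^2+\frac{ah}{p+1}\int Q^{p+1}=0$.
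\end{proof}

\subsection{The approximate solution}
The radius must solve $\ddot R=2\lambda^{-3}\kappa(b,h)$. Put $\dot R^2=V^2+R^{-2\nu}z(R)$. It is enough to solve
\[
z(R)=-4R^{2\nu}\int_R^\infty\tilde\kappa\Big(\rho^{2\nu-1}\sqrt{V^2+\rho^{-2\nu}z(\rho)},\ \rho^{\nu-1}\Big)\frac{d\rho}{\rho^{1+2\nu}} .
\]
Suppose $|z-c_*^2|\le c_*^2/2$. Both arguments of $\tilde\kappa$ tend to zero as $\rho\to\infty$; here we use $\nu<\frac12$ if $V>0$. The derivative of the first argument in $z$ is $O(\rho^{\nu-1})$, and $-\frac2\nu\tilde\kappa(0,0)=c_*^2$. The contraction principle therefore gives a solution for large $R$, with $z\to c_*^2$. We define $R(t)$ by $\dot R=(V^2+R^{-2\nu}z)^{1/2}$, and $\theta$ by $\dot\theta=\xi^2+\lambda^{-2}\omega(b,h)$. Then \eqref{Rlaw} holds and, for some $c>0$,
\begin{equation}\label{sizes}
\frac{\dot R}R\sim\frac1t,\qquad \frac1\lambda\lesssim\dot R\lesssim1,\qquad h\lesssim b\sim\frac{\lambda^2}t\lesssim t^{-c},\qquad |\ddot R|\lesssim\frac1{\lambda^2R}\lesssim\frac1{\lambda t}.
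\end{equation}

Let $N$ be given. Take $n_0$ large, and then $\delta\in(0,\frac14)$ so small that $|P/Q-1|\le\frac12$ for $|y|\le2b^{-\delta}$ and large $t$. Define
\[
\tilde P=\chi(b^\delta y)P,\qquad U=\T\tilde P,\qquad \Psi=(i\partial_t+\Delta)U+F(U).
\]
For $|y|\le b^{-\delta}$, Taylor's formula bounds $\mathcal E(\tilde P)$ and its $y$-derivative by $b^{n_0+1}Q$ times a polynomial in $y$. For $|y|\ge b^{-\delta}$ both decay faster than any power of $t$, because $F\in C^1$. Thus, if $n_0$ is large enough,
\begin{equation}\label{Psi}
\|\Psi(t)\|_\Sigma\le t^{-N}\qquad\text{for }t\ge t_0(N).
\end{equation}

The terms of degree one do not depend on $N$, and all higher terms are $o(b)$. So \emph{the implicit constants in \eqref{sizes}, and from here to the end of Section \ref{sec:exact}, do not depend on $N$, provided $t\ge t_0(N)$.} We write $\cO(b)$ for a function which is $\lesssim be^{-\varkappa|y|}$ for each fixed $\varkappa<1$, together with each fixed derivative in $s$ and $y$. Then $\tilde P=Q+\cO(b)$.

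Define $Z_1$ and $Z_2$ by
\begin{equation}\label{Zdef}
Z_1=iU,\qquad \partial_tU=(\lambda^{-2}-\xi^2)Z_1-\lambda^{-1}\dot R\,Z_2 .
\end{equation}
Differentiating $U$ gives $Z_2=\T\big(\tilde P_y+\frac hb\cO(b)\big)$. By \eqref{bh} and \eqref{sizes}, $h/b$ and its $s$-derivatives are bounded. Using the linear part of \eqref{profile} for the last bound, we get
\begin{equation}\label{Z}
Z_1=\T(iQ+\cO(b)),\qquad Z_2=\T(Q'+\cO(b)),\qquad\|(i\partial_t+\Delta)Z_j\|\lesssim\lambda^{-2}.
\end{equation}

\section{The Shell Channel}\label{sec:exact}

\subsection{A coercive observable}
Let $q=\dot R/(2R)$ and
\[
\cH=-(\nabla-iqx)^2+\frac{1+|x|^2/R^2}{2\lambda^2},\qquad \|\ep\|_*^2=\la\cH\ep,\ep\ra,\qquad \cR=\cH U-F(U).
\]
Then $\|\ep\|\lesssim\lambda\|\ep\|_*$ and $t^{-2}\|\ep\|_\Sigma\lesssim\|\ep\|_*\lesssim\|\ep\|_\Sigma$. We denote the Heisenberg derivative by $D_H\cH=\partial_t\cH+[-i\Delta,\cH]$.

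\begin{lem}\label{lem:H}
For large $t$ and radial $\ep\in\Sigma$ the following hold.
\begin{enumerate}
\item $|\la(D_H\cH)\ep,\ep\ra|\lesssim t^{-1}\|\ep\|_*^2$.
\item $\|(\cH-F'(U))Z_j\|\lesssim t^{-1}$ for $j=1,2$.
\item $|U|^{p-2}|\cR|\lesssim t^{-1}\lambda^{-2}$ for $|y|\le b^{-\delta}$. Elsewhere $\cR$ decays faster than any power of $t$.
\item If $\la\ep,Z_1\ra=\la\ep,Z_2\ra=0$, then $\|\ep\|_*^2\lesssim\la(\cH-F'(U))\ep,\ep\ra+C\lambda^{-2}\la\ep,U\ra^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operator $\cH$ is quadratic, so $D_H\cH$ is given exactly by the classical flow $\dot x=2k$, $\dot k=0$. Put $\pi=k-qx$ and $X=x/R$. Then $\dot\pi=-2q\pi-\frac12\ddot RX$ and $\dot X=2\pi/R$. Hence $D_H\cH$ has Weyl symbol
\[
-4q|\pi|^2-2\nu q\lambda^{-2}(1+|X|^2)+\Big(\frac2{\lambda^2R}-\ddot R\Big)X\cdot\pi ,
\]
and the claim follows from \eqref{sizes}.

(2), (3) On profiles we have
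\begin{align*}
\cH\T f&=\lambda^{-2}\T\Big[-\big(\partial_y-\tfrac i2by\big)^2+\frac{c_dh^2}{(1+hy)^2}+\frac{1+(1+hy)^2}2\Big]f,\\
F'(U)\T f&=\lambda^{-2}\T\big[(1+hy)^{-a}F'(\tilde P)f\big].
\end{align*}
Fix $\varkappa\in(0,1)$ with $\varkappa\ge2-p$. Since $|\tilde P|\le2Q$, we have $|F'(\tilde P)-F'(Q)|\lesssim Q^{p-2}|\tilde P-Q|\lesssim b$. Now (2) follows from \eqref{Z}, from $L_-Q=L_+Q'=0$ and from $b\lambda^{-2}\sim t^{-1}$. In the same way, the equation for $Q$ gives $|\cR|\lesssim t^{-1}\lambda^{-\frac2{p-1}}e^{-\varkappa|y|}$. This implies (3), because $|U|\sim\lambda^{-\frac2{p-1}}e^{-|y|}$ for $|y|\le b^{-\delta}$.

(4) Define $f$ by $\T f=\chi(b^\delta y/2)\ep$. On the support of $f$, both $by$ and $hy$ tend to zero uniformly. The formulas above give
\begin{gather*}
|\mathbb S^{d-1}|\lambda^{-2}\|f\|_{H^1}^2\le(1+o(1))\|\ep\|_*^2,\\
\la F'(U)\ep,\ep\ra=|\mathbb S^{d-1}|\lambda^{-2}\la F'(Q)f,f\ra+o(\|\ep\|_*^2).
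\end{gather*}
By \eqref{Z}, $\la f,iQ\ra$ and $\la f,Q'\ra$ are $o(\|\ep\|)$, and $|\la f,Q\ra|\lesssim|\la\ep,U\ra|+o(\|\ep\|)$. Now apply \eqref{wein}.
\end{proof}

\subsection{The backward estimate}

\begin{prop}\label{prop:back}
Let $K$ be large and $N=3K$. There is $t_0$ such that, for every $T>t_0$, the solution $u_T$ of \eqref{NLS} with $u_T(T)=U(T)$ satisfies $\|u_T(t)-U(t)\|_\Sigma\le t^{-1}$ on $[t_0,T]$.
\end{prop}

\begin{proof}
\textbf{Step 1: Modulation.} We use the two exact symmetries, phase rotation and time translation. Write
\[
u_T(t)=e^{i\vartheta(t)}\big(U(\sigma(t))+\ep(t)\big),\qquad\la\ep,Z_1\ra=\la\ep,Z_2\ra=0,
\]
with $\sigma(T)=T$ and $\vartheta(T)=0$. Here and below, every object built from $U$ or $R$ is evaluated at time $\sigma(t)$. We work on an interval $[t_1,T]\subset[t_0,T]$ on which
\begin{equation}\label{boot1}
\|\ep\|_*\le t^{-K},\qquad|\sigma-t|\le1 .
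\end{equation}
By \eqref{Z}, the Gram matrix of $Z_1,Z_2$ is uniformly invertible. So the implicit function theorem provides $C^1$ functions $\sigma,\vartheta$ near $T$, and continues them as long as \eqref{boot1} holds. It suffices to improve \eqref{boot1}.

Put $B=F(U+\ep)-F(U)$ and $B_2=B-F'(U)\ep$. By \eqref{Zdef},
\begin{equation}\label{eps}
\partial_t\ep=i(\Delta\ep+B)+\mu_1Z_1+\mu_2Z_2+i\Psi-i\dot\vartheta\ep,
\end{equation}
where $\mu_1=-\dot\vartheta-(\dot\sigma-1)(\lambda^{-2}-\xi^2)$ and $\mu_2=(\dot\sigma-1)\dot R/\lambda$. In particular $|\dot\sigma-1|+|\dot\vartheta|\lesssim t|\mu|$.

With $p_0=\min(p,2)>1$, Sobolev's inequality gives $|\la B_2,f\ra|\lesssim\|\ep\|_{H^1}^{p_0}\|f\|_{H^1}$. We differentiate the orthogonality conditions, and use \eqref{Z} and $|F'(U)|\lesssim\lambda^{-2}$. This gives
\[
|\mu|\lesssim\lambda^{-2}\|\ep\|+t^{-N}+t^C\big(\|\ep\|_\Sigma^{p_0}+\|\ep\|_\Sigma|\mu|\big),
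\]
with $C$ independent of $K$. For large $K$ it follows that
\begin{equation}\label{mod}
|\mu|\lesssim\lambda^{-1}t^{-K},\qquad|\dot\sigma-1|+|\dot\vartheta|\lesssim t^{1-K},\qquad|\sigma-t|+|\vartheta|\lesssim t^{2-K}.
\end{equation}

\textbf{Step 2: The functional.} Call a term \emph{negligible} if it is $O(t^{C-(2+c)K})$ with $C,c>0$ independent of $K$. For large $K$ such a term is $o(t^{-2K-1})$. Define
\[
\mathcal G=\int\big[G(U+\ep)-G(U)-\operatorname{Re}(F(U)\bar\ep)\big],\qquad\mathcal F=\tfrac12\|\ep\|_*^2-\mathcal G .
\]
The difference $\mathcal G-\frac12\la F'(U)\ep,\ep\ra$ is negligible. By conservation of mass and \eqref{Psi},
\[
2\la\ep,U\ra=\|U(T)\|^2-\|U(\sigma)\|^2-\|\ep\|^2=O(t^{1-2K}).
\]
So Lemma \ref{lem:H}(4) gives
\begin{equation}\label{coer}
\|\ep\|_*^2\lesssim|\mathcal F|+t^{-2K-1}.
\end{equation}

\textbf{Step 3: Its derivative.} Let $\cA=\cH+\Delta$. Then $i\cA$ is the sum of $-2q(x\cdot\nabla+\frac d2)$ and a purely imaginary function. The integrand of $\mathcal G$ is gauge invariant and homogeneous of degree $p+1$ in $(U,\ep)$. Its gradients in $\ep$ and $U$ are $B$ and $B_2$. Therefore
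\[
\la B,i\cA\ep\ra+\la B_2,i\cA U\ra=-d(p-1)q\,\mathcal G .
\]
We also have
\[
i(\Delta\ep+B)=-i(\cH\ep-B)+i\cA\ep,\qquad\partial_tU-i\cA U=-i(\cR+\Psi).
\]
Combining these identities with \eqref{eps}, we find
\begin{align*}
\dot{\mathcal F}={}&\tfrac12\la(D_H\cH)\ep,\ep\ra+d(p-1)q\,\mathcal G+\la B_2,i\cR\ra+\sum_j\mu_j\la\ep,(\cH-F'(U))Z_j\ra\\
&-\sum_j\mu_j\la B_2,Z_j\ra+\la(\cH-F'(U))\ep,i\Psi\ra+\dot\vartheta\la B,i\ep\ra\\
&+(\dot\sigma-1)\big(\tfrac12\la(\partial_t\cH)\ep,\ep\ra-\la B_2,\partial_tU\ra\big).
\end{align*}
This is legitimate for solutions in $\Sigma$. Indeed, up to the conserved energy and a function of $\sigma$, $\mathcal F$ equals $\frac12\la\cA u_T,u_T\ra-\la e^{-i\vartheta}u_T,\cR\ra$. So only the virial identities and the weak form of \eqref{NLS} are involved.

The last two lines are negligible, by \eqref{Psi} and \eqref{mod}. Each term of the first line is $O(t^{-2K-1})$, by Lemma \ref{lem:H} and \eqref{mod}. For the third term we use that $|B_2|\lesssim|U|^{p-2}|\ep|^2$ if $p\le2$. If $p>2$ this bound has an extra term $|\ep|^p$, whose contribution is negligible.

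Since $\mathcal F(T)=0$, integration and \eqref{coer} give
\[
\|\ep\|_*^2\le C_1(K^{-1}+t^{-1})\,t^{-2K},
\]
with $C_1$ independent of $K$. Choose $K$ large, and then $t_0$ large. This bound and \eqref{mod} improve \eqref{boot1}, which therefore holds on $[t_0,T]$. By \eqref{mod} again, $\|u_T(t)-U(t)\|_\Sigma\lesssim t^{C-K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shell}]
The data $u_T(t_0)$ are bounded in $\Sigma$. Along a sequence $T\to\infty$ they converge in $L^2$ to a radial function $u(t_0)\in\Sigma$. The flow is continuous in $L^2$, so the corresponding solution satisfies $\|u(t)-U(t)\|_\Sigma\le t^{-1}$ for all $t\ge t_0$. Since $\tilde P=Q+\cO(b)$, this gives \eqref{shell}. Lemma \ref{lem:thin} with $W=\lambda$ shows that $u$ does not resolve.
\end{proof}

\section{Propagation Estimates and Stable Self-Trapping}

In this section $d=2$ and $\frac{23}{10}\le p<\frac73$. The argument is independent of Sections \ref{sec:app} and \ref{sec:exact}, and we reassign the letters used there.

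\subsection{The pseudo-conformal frame}
Write $u(t,x)=t^{-1}e^{i|x|^2/4t}\,\overline{w(\tau,x/t)}$ with $\tau=1/t$. Then
\begin{equation}\label{w}
i\partial_\tau w+\Delta w+gF(w)=0,\qquad g=\tau^{p-3},
\end{equation}
and we follow $w$ as $\tau$ decreases to $0$. Set
\[
\varepsilon=\frac{7-3p}{5-p}\in\Big(0,\frac1{27}\Big],\qquad\gamma=1+\varepsilon,\qquad\lambda=\tau^{\gamma/2},\qquad\text{so that}\quad g=\lambda^{-\frac{5-p}2}.
\]
Let $\KK=\|\nabla w\|^2$, $\PP=\frac{2g}{p+1}\int|w|^{p+1}$ and $E=\KK-\PP$. The mass $M=\|w\|^2$ is conserved, and
\begin{equation}\label{dE}
E'=\frac{3-p}\tau\,\PP\ge0,\qquad(\tau^\gamma E)'=\frac\gamma4\tau^{\gamma-1}\big(4\KK-(p-1)\PP\big).
\end{equation}
The last bracket is the virial of the \emph{one dimensional} equation.

At a small time $\tau_0$, with $\lambda_0=\lambda(\tau_0)$, we take radial data in $H^2$ such that
\begin{equation}\label{data}
\|w\|<C_0,\qquad\|\Delta w\|<C_0\lambda_0^{-2},\qquad E<-\lambda_0^{-2},\qquad\|\nabla w\|_{L^2(r<3)}<1 .
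\end{equation}
These conditions are open. To see that they can be met, fix an even $\phi\in C_c^\infty(\R)$ with $\int|\phi'|^2-\frac2{p+1}\int|\phi|^{p+1}<-1$. Then $\lambda_0^{-1/2}\phi((r-4)/\lambda_0)$ satisfies \eqref{data} for some $C_0$ and all small $\tau_0$. We fix this $C_0$. Implicit constants depend only on $C_0$ and $p$, and $\tau_0$ is small in terms of them.

Since $F\in C^2$, equation \eqref{w} has a local solution in $H^2$. It continues in $\tau>0$ as long as its $H^2$ norm stays bounded.

\subsection{Interior estimate}

\begin{prop}\label{prop:int}
The solution exists on $(0,\tau_0]$ and satisfies
\begin{equation}\label{apriori}
\KK+\PP\lesssim\lambda^{-2},\qquad\|w\|_{L^\infty}\lesssim\lambda^{-\frac12},\qquad\|w\|_{L^\infty(r\le3/2)}\lesssim\tau^{-\frac16}.
\end{equation}
\end{prop}

\begin{proof}
Let $\zeta=(2+\tau^{1/20}-r)_+$, a weight that shrinks as $\tau$ decreases. Put $X=\|\zeta\nabla w\|$ and $Y=\|\Delta w\|$. We run a continuity argument for the bounds
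\begin{equation}\label{boot2}
X\le\tau^{-\frac17},\qquad Y\le\tau^{-\frac98},
\end{equation}
which hold strictly at $\tau_0$.

\textbf{Step 1: \eqref{boot2} implies \eqref{apriori}.} On the disc $r\le\frac32$ we have $\zeta\ge\frac12$, and $\|w\|_{L^\infty}\lesssim\|w\|_{H^1}^{1-\alpha}\|w\|_{H^2}^\alpha$ for any fixed small $\alpha>0$. This gives the last bound in \eqref{apriori}. For $r\ge1$, integrating $\partial_r|w|^2$ and $\partial_r(\zeta|w|^2)$ from $r$ to $\infty$, as in \cite{OT}, gives
\begin{equation}\label{strauss}
r|w|^2\lesssim\KK^{\frac12},\qquad\zeta|w|^2\lesssim1+X .
\end{equation}
Since $p\ge\frac{23}{10}$, we have $g\tau^{-(p-1)/6}\le\tau^{-11/12}$. Hence
\begin{equation}\label{pot}
g\zeta|w|^{p-1}\lesssim\tau^{-\frac{11}{12}}\quad\text{on }\R^2 .
\end{equation}
By \eqref{dE}, $E<0$ for $\tau\le\tau_0$. Thus $\KK\le\PP\lesssim\tau^{-11/12}+g\KK^{(p-1)/4}$, which gives $\KK+\PP\lesssim\lambda^{-2}$. The $L^\infty$ bound now follows from \eqref{strauss}.

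\textbf{Step 2: Improvement of $X$.} Differentiating \eqref{w} in $x$, we get
\[
(X^2)'\ge\int\Big(\tfrac1{10}\tau^{-\frac{19}{20}}-Cg\zeta|w|^{p-1}\Big)\zeta|\nabla w|^2-CXY .
\]
The integral is nonnegative by \eqref{pot}. Therefore
\[
X(\tau)\le3+C\int_\tau^{\tau_0}Y\lesssim\tau^{-\frac18}.
\]

\textbf{Step 3: Improvement of $Y$.} We use a modified energy, as in \cite{OV}. From \eqref{w} we get $(Y^2)'=-2g\la\Delta F(w),w_\tau\ra$. Write $\Delta F(w)=F'(w)\Delta w+\Gamma$, so that $|\Gamma|\lesssim|w|^{p-2}|\nabla w|^2$. The symmetry of $F'$ gives $\la F(w),\Delta w\ra'=\la2\Delta F(w)-\Gamma,w_\tau\ra$. Hence
\begin{equation}\label{E2}
\big(Y^2+g\la F(w),\Delta w\ra\big)'=-g\la\Gamma,w_\tau\ra+g'\la F(w),\Delta w\ra .
\end{equation}
Here $g\|F(w)\|\lesssim\lambda^{-2}=\tau^{-1-\varepsilon}$, and so $\|w_\tau\|\lesssim\tau^{-9/8}$. For $r\ge1$ we have $g|w|^{p-2}\lesssim\lambda^{-3/2}$ and $|\nabla w|^2\lesssim\lambda^{-1}Y$. For $r\le1$ we use $\|\nabla w\|_{L^4}^2\lesssim\|w\|_{H^1}\|w\|_{H^2}$ on the unit disc. This gives
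\[
g\|\Gamma\|\lesssim\lambda^{-3}Y^{\frac12}+g\,\tau^{-\frac{p-2}6-\frac17-\frac98}\le\tau^{-\frac{33}{16}-\frac{3\varepsilon}2}+\tau^{-\frac{11}{12}-\frac98}\lesssim\tau^{-2.12}.
\]
The right side of \eqref{E2} is thus $O(\tau^{-3.245})$. Integrating from $\tau_0$ and using \eqref{data}, we get $Y^2\lesssim\tau^{-2.245}$.

Since $\frac18<\frac17$ and $2.245<\frac94$, both bounds in \eqref{boot2} are improved when $\tau_0$ is small.
\end{proof}

\subsection{A virial inequality with an optimized weight}
We show that the virial in \eqref{dE} is almost nonnegative on average. Fix $0\le\psi\in C_c^\infty(\frac12,1)$ with $\int\psi(\tau)\,d\tau/\tau=1$.

\begin{prop}\label{prop:virial}
For $0<\bar\tau\le\tau_0$,
\[
\int\psi(\tau/\bar\tau)\,\tau^{\gamma-1}\big(4\KK-(p-1)\PP\big)\,d\tau\ge-C\bar\tau^{\varepsilon/16}.
\]
\end{prop}

\begin{proof}
Throughout, $\tau\in[\bar\tau/2,\bar\tau]$. Set
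\[
\eta=\bar\tau^{\varepsilon/4},\qquad\ell=\bar\tau^{1/2},\qquad\sigma=\eta\ell,\qquad\text{so that}\quad\lambda\sim\eta\sigma .
\]
Let $j\ge0$ be an even mollifier supported in $[-\sigma,\sigma]$, with $\int j=1$ and $|j^{(k)}|\lesssim\sigma^{-1-k}$. Define the line density and the local mass by
\[
\varrho(\tau,r)=2\pi r|w|^2\,1_{r>0},\qquad m(\tau,r)=\int_{r-2\sigma}^{r+2\sigma}\varrho .
\]
By \eqref{apriori}, $m\lesssim\sigma\tau^{-1/3}\lesssim\eta$ for $r\le\frac54$. Since $w$ is continuous in $L^2$, we can choose $A=A(\bar\tau)>3$ such that $m\le\eta$ for $r\ge A-1$.

Let $\mathcal C$ be the set of continuous $\varphi\le0$ on $\R$ that vanish outside $[1,A]$ and satisfy $\varphi''\le1$ as distributions. Such functions have $|\varphi'|\le A$, so $\mathcal C$ is compact in the uniform norm. Define
\[
I_\varphi(\tau)=\int\Big((\varphi*j)\,\varrho-\frac\varphi\ell\Big)dr,\qquad I(\tau)=\min_{\varphi\in\mathcal C}I_\varphi(\tau).
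\]
In Steps 1--3 we fix $\tau$ and a minimizer $\varphi$.

\textbf{Step 1: The size of the weight.} For $c>0$ the function $\min(\varphi+c,0)=\varphi+\min(c,|\varphi|)$ belongs to $\mathcal C$, because a minimum of concave functions is concave. Compare it with $\varphi$, divide by $c$ and let $c\to0$. We get $\int_{\{\varphi<0\}}(j*\varrho-\ell^{-1})\ge0$, and so
\[
|\{\varphi<0\}|\le M\ell .
\]
The positive part of the measure $\varphi''$ has density at most $1$. This density vanishes almost everywhere on $\{\varphi=0\}$, where $\varphi$ attains its maximum. Since $\int\varphi''=0$, the positive and the negative part both have mass at most $M\ell$. Hence
\begin{equation}\label{size}
|\varphi'|\le M\ell,\qquad|\varphi|\le M^2\ell^2,\qquad-M^3\ell^2\le I\le0 .
\end{equation}

\textbf{Step 2: There is little mass where $\varphi''\ne1$.} Consider the positive measure $\mu=1-\varphi''$ and the tent $\Theta(r)=(4\sigma-|r|)_+$. We have $\Theta''\ge-2\delta_0$. So for every Borel set $S\subset[\frac54,A-1]$, the function $\varphi-\frac12\Theta*(1_S\mu)$ belongs to $\mathcal C$. Minimality gives
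\[
\int_S\big(\Theta*j*\varrho-16\sigma^2/\ell\big)\,d\mu\le0 .
\]
Now $\Theta*j\ge\sigma$ on $[-2\sigma,2\sigma]$. Thus $m\le16\eta$ holds $\mu$-almost everywhere in $[\frac54,A-1]$. Outside this interval we already know that $m\lesssim\eta$. The negative part of $\varphi''$ satisfies $(\varphi'')_-\le\mu\le1+(\varphi'')_-$. We conclude that
\begin{equation}\label{light}
m\lesssim\eta\ \text{ on }\operatorname{supp}\mu,\qquad\int m\,d\mu\le\int m\,dr+C\eta M\ell\lesssim\sigma .
\end{equation}

\textbf{Step 3: The virial identity.} Let $\Phi=\varphi*j$, viewed as a smooth radial function supported in $r\ge\frac12$. Then $1-\Phi''=\mu*j\ge0$, and by \eqref{light}
\begin{equation}\label{err}
\int|(\mu*j)^{(k)}|\,\varrho\,dr\lesssim\sigma^{-1-k}\int m\,d\mu\lesssim\sigma^{-k},\qquad k=0,1,2 .
\end{equation}
If $r\ge1$ lies in the support of $\mu*j$, the mass within distance $\sigma$ of $r$ is $O(\eta)$. The one dimensional Sobolev inequality then gives
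\[
|w(r)|^2\lesssim\eta\sigma^{-1}+\eta^{\frac12}\KK^{\frac12}\lesssim\eta^{\frac12}\lambda^{-1}.
\]
The final bound also holds for $r\le1$, by \eqref{apriori}. With \eqref{err} for $k=0$, and since $p>2$, we get
\begin{equation}\label{err2}
g\int(1-\Phi'')|w|^{p+1}\,dx\lesssim\eta^{\frac14}\lambda^{-2}.
\end{equation}

With $\varphi$ held fixed, the radial virial identity reads
\[
I_\varphi''=4\int\Phi''|\nabla w|^2-\frac{2(p-1)}{p+1}\,g\int\Big(\Phi''+\frac{\Phi'}r\Big)|w|^{p+1}-\int\Delta^2\Phi\,|w|^2 ,
\]
where $\Delta^2\Phi=\Phi^{(4)}+2r^{-1}\Phi'''-r^{-2}\Phi''+r^{-3}\Phi'$. The first term is at most $4\KK$. By \eqref{size} and \eqref{err}, the last term is $O(\sigma^{-2})=O(\eta^2\lambda^{-2})$, and the term with $\Phi'/r$ is $O(\ell\lambda^{-2})$. Together with \eqref{err2}, this shows that at the time $\tau$ where $\varphi$ is a minimizer,
\begin{equation}\label{vir}
I_\varphi''\le4\KK-(p-1)\PP+C\eta^{\frac14}\lambda^{-2}.
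\end{equation}
The constant does not depend on $A$.

\textbf{Step 4: Letting the weight move.} For fixed $\bar\tau$, the functions $I_\varphi$, $\varphi\in\mathcal C$, are bounded in $C^2$. So their minimum $I$ is semiconcave, and the singular part of $I''$ is nonpositive. At almost every $\tau$, $I$ has a second order Taylor expansion and is touched from above by $I_\varphi$, where $\varphi$ is a minimizer at $\tau$. At such points $I''\le I_\varphi''$. Hence \eqref{vir} holds in the sense of distributions with $I$ in place of $I_\varphi$.

Test this inequality against $\psi(\tau/\bar\tau)\tau^{\gamma-1}$ and integrate by parts twice. By \eqref{size}, $I''$ contributes $O(\bar\tau^{\gamma-2}\ell^2)=O(\bar\tau^\varepsilon)$. The error term contributes $O(\eta^{1/4})=O(\bar\tau^{\varepsilon/16})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
By time translation we may prescribe the data at $t_0=1/\tau_0$. The map $u(t_0)\mapsto w(\tau_0)$ is continuous from $\Sigma^2$ to $H^2$. So \eqref{data} defines an open subset of $\Sigma^2_{rad}$, and it contains smooth compactly supported functions. By uniqueness in the $L^2$ theory, the transform of $w$ is the solution $u$ of \eqref{NLS}.

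Let $e(\bar\tau)=\int\psi(\tau/\bar\tau)\,\tau^\gamma E(\tau)\,d\tau/\tau$. By \eqref{dE} and \eqref{data}, $e(\tau_0)\le-2^{-\gamma}$. By \eqref{dE} and Proposition \ref{prop:virial}, $\bar\tau e'(\bar\tau)\ge-C\bar\tau^{\varepsilon/16}$. If $\tau_0$ is small, it follows that
\[
e(\bar\tau)\le-2^{-\gamma}+C\tau_0^{\varepsilon/16}\le-\tfrac14\qquad\text{for all }\bar\tau\le\tau_0 .
\]
As $E$ is negative and nondecreasing, $e(2\tau)\ge(2\tau)^\gamma E(\tau)$. Therefore $\PP\ge-E\gtrsim\lambda^{-2}$ for $\tau\le\tau_0/2$. With \eqref{apriori} this gives $\|w\|_{L^\infty}\sim\lambda^{-1/2}$.

Let $|w(\tau)|$ attain its maximum at radius $r(\tau)$. By \eqref{apriori} and \eqref{strauss}, $\frac32\le r(\tau)\le C$. For $r,r'\ge1$ we have $|w(r)-w(r')|\lesssim\lambda^{-1}|r-r'|^{1/2}$. So the annulus $|r-r(\tau)|\le\lambda/2$ carries mass at least $c>0$.

We return to $u$ and put $R(t)=t\,r(1/t)$. Since $t\lambda=t^\nu$ and $t^{-1}\lambda^{-1/2}=t^{-2/(5-p)}$, we obtain \eqref{open}. Lemma \ref{lem:thin} shows that $u$ does not resolve.
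\end{proof}

\section{The Free Channel}

\begin{proof}[Proof of Theorem \ref{thm:free}]
For $p<p_*$ the statement follows from Theorem \ref{thm:shell} and the first claim of Lemma \ref{lem:thin}. Let $p>p_*$, so that $\beta=a+\frac{p-1}4-1>0$. Fix $\delta>0$; constants may depend on $\delta$ and $u$.

\textbf{Step 1: Decay of the interaction in a cone.} For large $T$, let $v=(1-\chi(2r/\delta T))\,r^{\frac{d-1}2}u$, extended by zero to $r<0$. On $[T,2T]\times\R$,
\[
i\partial_tv+\partial_r^2v=Wv+f,\qquad W=-|u|^{p-1}1_{r\ge\delta T/2}.
\]
The $H^1$ bound gives $\|f\|\lesssim T^{-1}$. Conservation of mass gives $\|W\|_{L^{2/(p-1)}(dr)}\lesssim T^{-a}$. The pair $(k,n)=(\frac8{p-1},\frac4{3-p})$ is Strichartz admissible in one dimension, and H\"older's inequality gives
\[
\|Wv\|_{L^{k'}_tL^{n'}_r}\lesssim T^{-\beta}\|v\|_{L^k_tL^n_r}.
\]
The Strichartz estimates \cite{Caz} thus yield $\|v\|_{L^4_tL^\infty_r}\lesssim1$. Hence $\int_T^{2T}\|u\|_{L^\infty(r\ge\delta t)}^{p-1}\,dt\lesssim T^{-\beta}$. Summing over dyadic $T$, we get
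\begin{equation}\label{short}
\int_1^\infty\|F(u(s))\|_{L^2(|x|\ge\delta s)}\,ds<\infty .
\end{equation}

\textbf{Step 2: Incoming and outgoing waves.} This step is standard; compare \cite{Tao04,HJW}. Let $u_+$ be a weak limit in $H^1$ of $e^{-is_n\Delta}u(s_n)$, for a sequence $s_n\to\infty$ independent of $\delta$. Fix a unit vector $e$ and $\Lambda\ge1$. Write $\chi(|\xi|/\Lambda)=\phi_+(\xi)+\phi_-(\xi)$, where $\phi_\pm\in C_c^\infty$ are supported in $\{2\xi\cdot e\ge3\delta\}$ and $\{2\xi\cdot e\le4\delta\}$ respectively. Let $J_\pm=1_{x\cdot e\ge10\delta t}\,\phi_\pm(-i\nabla)$. Non-stationary phase gives
\begin{align*}
\|J_+e^{i(t-s)\Delta}1_{|x|\le\delta s}\|_{L^m\to L^2}&\lesssim s^{-2},&&s\ge t,\\
\|J_-e^{i(t-s)\Delta}1_{|x|\le\delta t}\|_{L^m\to L^2}&\lesssim t^{-2},&&0\le s\le t,
\end{align*}
for $1\le m\le2$. In particular, $J_-e^{it\Delta}\to0$ strongly on $L^2$. Recall that $F(u)$ is bounded in $L^{(p+1)/p}$.

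Apply Duhamel's formula on $[t,s_n]$ and let $n\to\infty$. By \eqref{short} and the first bound, $J_+(u(t)-e^{it\Delta}u_+)\to0$. Next apply it on $[t_1,t]$, and let first $t$ and then $t_1$ tend to infinity. By \eqref{short} and the second bound, $J_-u(t)\to0$.

The difference $u(t)-e^{it\Delta}u_+$ is bounded in $H^1$, so we may let $\Lambda\to\infty$. It follows that this difference tends to zero in $L^2(x\cdot e\ge10\delta t)$. Finitely many such half-spaces cover $|x|\ge20\delta t$, and $\delta$ is arbitrary.
\end{proof}

\section{A Halo for a Compactly Supported Interaction}

We choose the solution first, and then read off the interaction. The interaction is autonomous because the density near the origin is strictly monotone in time.

\begin{proof}[Proof of Theorem \ref{thm:halo}]
\textbf{Step 1: The exterior.} Let $\Gamma$ be the contour $k=e^{s+\frac i2\tanh s}$, $s\in\R$. On $\Gamma$, the function $\operatorname{Im}(k^2+2/k)$ is positive except for a nondegenerate zero at $k=1$, and it grows exponentially in $|s|$. So
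\[
v(t,r)=c\int_\Gamma e^{ik^2t+2i/k-kr}\,\frac{dk}k
\]
solves $i\partial_tv+\partial_r^2v=0$ for $t,r>0$. Put $\mu=t^{-1/3}$, and replace $\Gamma$ by $\mu\Gamma$ using Cauchy's theorem. After rescaling $k$, the exponent becomes $i(k^2+2/k)/\mu-k\mu r$. Laplace's method at the critical point $k=1$ gives
\[
v(t,r)=\mu^{\frac12}e^{3i/\mu}f(\mu,\mu r),
\]
where $f(\mu,\cdot)$ has a full expansion in powers of $\mu$, in every $H^n(0,\infty)$, that can be differentiated term by term. Thus $f$ is smooth up to $\mu=0$. We choose $c$ so that $f(0,y)=e^{-y}$. For fixed $r_0$,
\[
\int_{r_0}^\infty|v|^2\,dr=\int_{\mu r_0}^\infty|f|^2\,dy=\tfrac12-\mu\,m(\mu),
\]
where $m$ is smooth and $m(0)-r_0$ does not depend on $r_0$. Fix $r_0$ so large that $m(0)>0$.

\textbf{Step 2: The interior.} For $0\le\mu\le\mu_0$ small and $|x|\le r_0$, choose a smooth positive radial function $B(\mu,x)$ such that
\[
B=r^{-2}|f(\mu,\mu r)|^2\ \text{ near }r=r_0,\qquad\int_0^{r_0}B\,r^2\,dr=m(\mu).
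\]
To do so, take an extension with integral less than $m(0)/2$ and add a multiple of a fixed bump. Let $\rho=\mu B$, and define a radial phase $\Phi$ by
\[
2r^2\rho\,\partial_r\Phi=-\partial_t\int_0^r\rho\,s^2\,ds,\qquad\Phi(t,r_0)=\arg v(t,r_0).
\]
Since $\partial_t=-\frac13\mu^4\partial_\mu$, the function $\Phi-3/\mu$ is smooth in $(\mu,x)$ up to $\mu=0$. Near $r_0$ we have $\int_0^r\rho s^2ds=\frac12-\int_r^\infty|v|^2$. The continuity equation for $v$ then shows that $\Phi=\arg v$ there.

Set $u=\sqrt\rho\,e^{i\Phi}$ for $r\le r_0$ and $u=v/r$ for $r\ge r_0$. This function is smooth and bounded in $H^1$, and it has the stated asymptotics. In the ball, $\partial_t\rho+2\nabla\cdot(\rho\nabla\Phi)=0$. Hence $i\partial_tu+\Delta u=Wu$ with the real potential
\[
W=B^{-\frac12}\Delta B^{\frac12}-\partial_t\Phi-|\nabla\Phi|^2 .
\]
It is smooth in $(\mu,x)$ up to $\mu=0$ and vanishes near $r=r_0$. We extend it by zero.

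For small $\mu_0$ we have $\partial_\mu(\mu B)>0$. So in the ball, $\mu$ is a smooth function of $(x,\rho)$ up to $\rho=0$. Thus $W=\mathcal N(x,|u|^2)$ for a smooth radial $\mathcal N$, which we extend to an element of $C_c^\infty(\R^3\times\R)$.
\end{proof}

\section{Epilogue: Comments and Conjectures}

The restrictions on $d$ and $p$ in Theorem \ref{thm:open} come from Proposition \ref{prop:int}, which controls the solution near the origin. We expect the conclusion to hold for all $d\ge2$ and $1+\frac2d<p<p_*$. We do not know whether the set can be taken open in $H^1_{rad}$, nor whether \eqref{cone} holds at $p=p_*$.

In the range \eqref{range}, a correct statement of asymptotic completeness must count shells as a channel. We propose the following.

\begin{conjec}
In the range \eqref{range}, every radial solution with Schwartz data is asymptotic in $L^2$ to the sum of a free wave, at most one standing wave, and at most countably many expanding shells.
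\end{conjec}

\begin{thebibliography}{99}

\bibitem{Caz} T. Cazenave. \emph{Semilinear Schr\"odinger Equations}. Courant Lecture Notes 10, AMS, 2003.

\bibitem{Cha} S. Chatterjee. \emph{Invariant measures and the soliton resolution conjecture}. Comm. Pure Appl. Math. 67 (2014).

\bibitem{CHS} X. Chen, J. Holmer and S. Shen. \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}. arXiv:2611.17291.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle. \emph{Classification of radial solutions of the focusing, energy-critical wave equation}. Cambridge J. Math. 1 (2013).

\bibitem{FGW} G. Fibich, N. Gavish and X.-P. Wang. \emph{Singular ring solutions of critical and supercritical nonlinear Schr\"odinger equations}. Physica D 231 (2007).

\bibitem{HJW} A. Hassell, Q. Jia and X. Wu. \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}. arXiv:2610.29265.

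\bibitem{HPR} J. Holmer, G. Perelman and S. Roudenko. \emph{A solution to the focusing 3d NLS that blows up on a contracting sphere}. Trans. Amer. Math. Soc. 367 (2015).

\bibitem{JL} J. Jendrej and A. Lawrie. \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}. arXiv:2203.09614.

\bibitem{Jia} Q. Jia. \emph{Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data}. arXiv:2608.20072.

\bibitem{LLT} S. Le Coz, D. Li and T.-P. Tsai. \emph{Fast-moving finite and infinite trains of solitons for nonlinear Schr\"odinger equations}. Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

\bibitem{LS} B. Liu and A. Soffer. \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}. arXiv:2501.07732.

\bibitem{LOC} P. S. Lomdahl, O. H. Olsen and P. L. Christiansen. \emph{Return and collapse of solutions to the non-linear Schr\"odinger equation in cylindrical symmetry}. Phys. Lett. A 78 (1980).

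\bibitem{Mar} Y. Martel. \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}. Amer. J. Math. 127 (2005).

\bibitem{Mer} F. Merle. \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}. Comm. Math. Phys. 129 (1990).

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel. \emph{On collapsing ring blow up solutions to the mass supercritical NLS}. Duke Math. J. 163 (2014); arXiv:1202.5218.

\bibitem{OT} T. Ogawa and Y. Tsutsumi. \emph{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}. J. Differential Equations 92 (1991).

\bibitem{OV} T. Ozawa and N. Visciglia. \emph{An improvement on the Br\'ezis--Gallou\"et technique for 2D NLS and 1D half-wave equation}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

\bibitem{Rap} P. Rapha\"el. \emph{Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}. Duke Math. J. 134 (2006).

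\bibitem{RS} P. Rapha\"el and J. Szeftel. \emph{Standing ring blow up solutions to the $N$-dimensional quintic nonlinear Schr\"odinger equation}. Comm. Math. Phys. 290 (2009).

\bibitem{Sof} A. Soffer. \emph{Soliton dynamics and scattering}. International Congress of Mathematicians, Vol. III, Eur. Math. Soc., 2006.

\bibitem{SW} A. Soffer and X. Wu. \emph{On the existence of self-similar solutions for some nonlinear Schr\"odinger equations}. arXiv:2205.14765.

\bibitem{Tao04} T. Tao. \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}. Dyn. Partial Differ. Equ. 1 (2004).

\bibitem{Tao07} T. Tao. \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}. Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{Tsu} Y. Tsutsumi. \emph{$L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups}. Funkcial. Ekvac. 30 (1987).

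\bibitem{TY} Y. Tsutsumi and K. Yajima. \emph{The asymptotic behavior of nonlinear Schr\"odinger equations}. Bull. Amer. Math. Soc. 11 (1984).

\bibitem{Wei} M. I. Weinstein. \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}. SIAM J. Math. Anal. 16 (1985).

\end{thebibliography}
\end{document}
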